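\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sech}{sech}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\bT}{\mathbf T}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\sn}[1]{\lVert #1\rVert_{\mathrm S}}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\inner}[1]{\langle #1\rangle}

\title[Optimal hypercontractivity for the Ising model]{Optimal Hypercontractivity and Log--Sobolev Inequalities for the Ising Model at High Temperature}
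\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an Ising model without external field whose couplings satisfy $\max_i\sum_j|J_{ij}|\le\beta_0$, where $\beta_0>0$ is an absolute constant, and let $\lambda$ be the spectral gap of its Glauber dynamics. We show that the Glauber semigroup is a contraction from $L_p$ to $L_q$ exactly when $t\ge\frac1{2\lambda}\log\big(\frac{q-1}{p-1}\big)$. This follows from a determination of the optimal Log--Sobolev constant, which equals $2/\lambda$ in every finite volume.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be a set of $n$ sites and let $J$ be a real symmetric matrix on $V$ with zero diagonal. We equip $\Omega=\{-1,1\}^V$ with the Ising measure
\[
\pi(\sigma)=\frac1Z\exp\Big(\sum_{\{i,j\}}J_{ij}\sigma_i\sigma_j\Big),
\qquad\text{and set}\qquad
\beta=\max_i\sum_j|J_{ij}|.
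\]
The heat-bath Glauber semigroup is $P_t=e^{-tA}$, where
\begin{equation}\label{eq:heatbath}
Af=\sum_{j\in V}\big(f-\pi[f\mid\sigma_k,\ k\ne j]\big).
\end{equation}
Its spectral gap $\lambda$ is the least nonzero eigenvalue of $A$. Given $1<p\le q<\infty$, one wants to know the first time $t_{p,q}$ at which $P_t$ is a contraction from $L_p(\pi)$ to $L_q(\pi)$. Testing on $1+\epsilon\varphi$, with $A\varphi=\lambda\varphi$ and $\epsilon\to0$, gives
\begin{equation}\label{eq:lower}
t_{p,q}\ge\tfrac1{2\lambda}\log\big(\tfrac{q-1}{p-1}\big).
\end{equation}
We prove that at high temperature there is equality, whatever the number of sites, the interaction graph and the signs of the couplings.

\begin{theorem}\label{thm:hyper}
There is an absolute constant $\beta_0>0$ such that, if $\beta\le\beta_0$, then for $1<p\le q<\infty$,
\[
\norm{P_tf}_q\le\norm f_p\ \text{ for all }f
\quad\Leftrightarrow\quad
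t\ge\frac1{2\lambda}\log\Big(\frac{q-1}{p-1}\Big).
\]
\end{theorem}

For $J=0$ this is the two-point inequality of Bonami, Gross and Beckner \cite{Bon,Gro,Bec}, together with tensorization. By Gross's theorem \cite{Gro}, the problem is tied to the best constant in the Log--Sobolev inequality (LSI). The program of computing that constant for finite Markov chains goes back to Diaconis and Saloff-Coste \cite{DSC}, who treated the biased two-point space and the complete graph. Even cycles were settled by Chen and Sheu \cite{CS}. All cycles of length at least $4$ were settled in 2026 by Yao \cite{Yao} and by Frank and Ivanisvili \cite{FI}; see also Xie and Zhang \cite{XZ}. These results pass to products. For $J\ne0$ there is no product structure, and the known results are estimates:
\begin{itemize}
\item On lattices, the LSI under mixing conditions is due to Holley and Stroock \cite{HS}, Stroock and Zegarli\'nski \cite{SZ}, Lu and Yau \cite{LY}, and Martinelli and Olivieri \cite{MO}.
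\item On general graphs, explicit entropy inequalities under conditions of Dobrushin type were found by Caputo, Menz and Tetali \cite{CMT}, Marton \cite{Mar}, and Caputo, M\"unch and Salez \cite{CMS}.
\item Spectral conditions on $J$ were treated by Bauerschmidt and Bodineau \cite{BB} and by Anari, Jain, Koehler, Pham and Vuong \cite{AJKPV}. Ferromagnets up to the critical point were treated by Bauerschmidt and Dagallier \cite{BD}.
\end{itemize}
Several of these works reach much lower temperatures than we do, but they do not identify the optimal constant. To our knowledge it was not known for any family of interacting Ising models on connected graphs of unbounded size, not even on the ring.

Write $\Ent(F)=\pi[F\log F]-\pi[F]\log\pi[F]$ and $\cE(f)=\pi[fAf]$. Theorem~\ref{thm:hyper} is a consequence of the following LSI.

\begin{theorem}\label{thm:lsi}
If $\beta\le\beta_0$, then
\[
\Ent(f^2)\le\frac2\lambda\,\cE(f),\qquad f:\Omega\to\mathbb R_+ .
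\]
The constant $2/\lambda$ is optimal, and equality holds only for constant $f$.
\end{theorem}

The hypothesis of zero field cannot be dropped. With a nonzero field, the best constant exceeds $2/\lambda$ already for $J=0$ \cite[Theorem A.2]{DSC}. Our proof is perturbative: we do not compute $\beta_0$, and we make no claim about the rest of the high-temperature phase.

A first consequence is the exact rate of entropy decay. On the ring, all the constants are explicit.

\begin{corollary}\label{cor:entropy}
If $\beta\le\beta_0$, then $\Ent(P_tF)\le e^{-2\lambda t}\Ent(F)$ for all $F\ge0$, and the rate $2\lambda$ is optimal. For the nearest-neighbour model on $\mathbb Z_n$ with $n\ge3$ and coupling $0\le J\le\beta_0/2$, the optimal LSI constant is $2/(1-\tanh 2J)$.
\end{corollary}

A second consequence locates the mixing time up to a bounded error. For $1\le q\le\infty$ and $0<\epsilon<2$, let
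\[
d_q(t)=\max_\sigma\Big\lVert\frac{P_t(\sigma,\cdot)}{\pi}-1\Big\rVert_q,
\qquad
t_q(\epsilon)=\inf\{t\ge0:d_q(t)\le\epsilon\}.
\]

\begin{corollary}\label{cor:mixing}
Let $\beta\le\beta_0$, and assume that the permutations of $V$ preserving $J$ act transitively. Then
\[
t_q(\epsilon)=\frac{\log n}{2\lambda}+O(1)\quad(1\le q<\infty),
\qquad
t_\infty(\epsilon)=\frac{\log n}{\lambda}+O(1),
\]
where the errors are bounded in terms of $q$ and $\epsilon$ only. The upper bounds hold without transitivity.
\end{corollary}

Cutoff in total variation for the Ising model is due to Lubetzky and Sly, on lattices \cite{LS13} and on general graphs at high temperature \cite{LS17}. Corollary~\ref{cor:mixing} expresses the location through the gap, for every $L_q$ distance, with no condition on degrees or signs.

Our method comes from Yao's solution for cyclic groups \cite{Yao}. Yao passes to a stationary point of the Log--Sobolev functional and takes differences of the stationarity equation. A secant estimate removes the logarithm, and the problem becomes the positivity of a combination $Q_2+Q_4-Q_3$ of \textbf{quadratic, quartic and cubic terms}, which is checked on the Fourier side. We carry out this reduction along the edges of the cube $\Omega$. Two new difficulties appear: the dimension is unbounded, and $\lambda$ is not explicit, so no error of quadratic order can be afforded. We meet them with three observations. The differenced equation is exactly symmetric for a suitable weight. The second variation forces $\log f$ to be close to the first band of eigenfunctions. On that band the cubic term is an odd function, so its mean is in fact of fourth order.

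\medskip
Section~\ref{sec:prelim} introduces a class of dynamics containing \eqref{eq:heatbath}, and describes their first band and their minimizers. Section~\ref{sec:reduction} shows that a nonconstant minimizer would satisfy $Q_2+Q_4-Q_3=0$, and deduces all the results from the positivity of this expression. That positivity is proved in Section~\ref{sec:even}, for the terms of even degree, and in Section~\ref{sec:cubic}, for the cubic term.

\section{Preliminary results and definitions}\label{sec:prelim}

Let $\sigma^i$ be the configuration $\sigma$ with the spin at $i$ reversed. For $F:\Omega\to\mathbb R$, put
\[
\tau_iF(\sigma)=F(\sigma^i),\qquad M_iF=\tfrac12(F+\tau_iF),\qquad \partial_iF=\tfrac12\sigma_i(F-\tau_iF).
\]
The functions $M_iF$ and $\partial_iF$ do not depend on $\sigma_i$, and
\begin{equation}\label{eq:leibniz}
\partial_i(FG)=M_iF\,\partial_iG+\partial_iF\,M_iG=F\,\partial_iG+\partial_iF\,\tau_iG .
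\end{equation}
We call $F$ even or odd according to its parity under $\sigma\mapsto-\sigma$. Each $\partial_i$ reverses parity, while $\tau_i$ and $M_i$ preserve it.

Write the Fourier--Walsh expansion as $F=\sum_S\hat F(S)\sigma_S$, where $\sigma_S=\prod_{i\in S}\sigma_i$, and set
\[
\norm F_*=\sum_S2^{|S|}|\hat F(S)|,\qquad \norm F_{*,k}=\sum_{S\ni k}2^{|S|}|\hat F(S)| .
\]
For a family of functions $F=(F_l)_{l\in V}$, define
\[
\tn F=\max\Big\{\max_l\norm{F_l}_*,\ \max_k\sum_l\norm{F_l}_{*,k}\Big\}.
\]

\begin{definition}
Let $\pi$ be a positive probability measure on $\Omega$ and let $0\le\delta<1$. A family $(c_j)_{j\in V}$ of even functions is \emph{$\delta$-admissible} if $\tn{(c_j-1)_j}\le\delta$ and $\tau_j(\pi c_j)=\pi c_j$ for all $j$. We associate with it the operator
\[
A=\sum_jA_j,\qquad A_j=c_j\sigma_j\partial_j .
\]
\end{definition}

Thus $|c_j-1|\le\delta$, and $-A$ generates the chain in which spin $j$ flips at rate $c_j/2$. This chain is irreducible and reversible for $\pi$. Since the rates are even, so is $\pi$. Reversibility gives
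\begin{equation}\label{eq:ibp}
\pi[c_iZ\,\partial_iH]=\pi[c_iZ\,\sigma_iH]\qquad\text{if $Z$ does not depend on $\sigma_i$}.
\end{equation}
In particular $\cE(F,G):=\pi[FAG]=\sum_j\pi[c_j\,\partial_jF\,\partial_jG]$. We abbreviate $\cE(F)=\cE(F,F)$.

\begin{lemma}\label{lem:ising}
If $\beta<1/10$, the operator \eqref{eq:heatbath} comes from a $10\beta$-admissible family.
\end{lemma}

\begin{proof}
Here $c_j=1-\sigma_j\tanh\ell_j$, with $\ell_j=\sum_kJ_{jk}\sigma_k$. These rates are even and reversible. The norm $\norm\cdot_*$ is submultiplicative, and
\[
\norm{FG}_{*,k}\le\norm F_{*,k}\norm G_*+\norm F_*\norm G_{*,k}.
\]
The Taylor coefficients of $\tanh$ and $\tan$ agree up to sign, and $\norm{\ell_j}_*\le2\beta$. Hence
\[
\norm{c_j-1}_*\le2\tan2\beta,\qquad
\norm{c_j-1}_{*,k}\le2\cdot\mathbf 1_{j=k}\tan2\beta+4|J_{jk}|\sec^22\beta .
\]
It remains to note that $2\tan2\beta+4\beta\sec^22\beta\le10\beta$.
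\end{proof}

From now on $A$ comes from a $\delta$-admissible family, and $\delta$ is smaller than a sufficiently small absolute constant $\delta_0$. The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants.

To keep our estimates independent of $n$, we use a Schur norm. For an array $a=(a_{i_1\dots i_m})$ indexed by $V^m$, let $\sn a$ be the largest sum of the $|a_{i_1\dots i_m}|$ obtained by fixing the value of one index and summing over all the others.

\begin{lemma}\label{lem:schur}
\begin{enumerate}
\item If $\sum_l1/q_l=1$, then
\[
\sum_{i_1,\dots,i_m}\big|a_{i_1\dots i_m}\xi^{(1)}_{i_1}\cdots\xi^{(m)}_{i_m}\big|\le\sn a\prod_l\norm{\xi^{(l)}}_{q_l}.
\]
\item If two arrays $a,b$ have exactly one index in common, their product, viewed as an array in all the indices, has norm at most $\sn a\sn b$. Summing over an index does not increase the norm.
\item For a family $F$ and $1\le m\le3$, the array $\norm{\partial_{k_1}\cdots\partial_{k_m}F_l}_\infty$, indexed by $(k_1,\dots,k_m,l)$, has norm at most $C\tn F$. For $m=1$ one can take $C=1/2$.
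\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is H\"older's inequality for the measure $|a|$. For (2), if the fixed index belongs to $a$, sum first over the indices that belong only to $b$; the other case is symmetric. For (3), bound each entry by $\sum_{S\supset\{k_1,\dots,k_m\}}|\hat F_l(S)|$ and use $|S|^m\le C2^{|S|}$.
\end{proof}

We will also use (1) in its dual form, which bounds the $\ell_q$ norm of the vector obtained by leaving one index free. By (3), the matrix
\[
\theta_{ij}=\norm{\partial_ic_j}_\infty\qquad\text{satisfies}\qquad\sn\theta\le\delta/2 .
\]

The next lemma describes the bottom of the spectrum. Such one-particle subspaces were constructed for the stochastic Ising model on $\mathbb Z^d$ by Minlos \cite{Min}. We give a short proof in the norm that we need.

\begin{lemma}\label{lem:band}
Every nonzero eigenvalue of $A$ lies in $[1-\delta,1+\delta]$ or in $[2-2\delta,\infty)$. The spectral subspace $\cH$ of the first interval has a basis of odd functions
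\[
\Phi_l=\sigma_l+T_l\quad(l\in V),\qquad \hat T_l(S)=0\ \text{ for }|S|<3,\qquad\tn T\le11\delta .
\]
\end{lemma}

\begin{proof}
Write $A=N+K$, where $N\sigma_S=|S|\sigma_S$ and $K\sigma_S=\sum_{j\in S}(c_j-1)\sigma_S$. The Fourier coefficients of $K\sigma_S$ have $\ell_1$ norm at most $\delta|S|$. Gershgorin's theorem, applied to the columns of $A$ in the Walsh basis, gives the first assertion and shows that $\dim\cH=n$.

We claim that, for every family $F$ of odd functions,
\begin{equation}\label{eq:NK}
\tn{N^{-1}KF}\le2\delta\tn F .
\end{equation}
Let $|S|$ be odd and $j\in S$. A Fourier coefficient of $c_j-1$ at a set $U$ sends $\sigma_S$ to $\sigma_{S'}$, where $S'=S\triangle U$ has odd size. Since $2^m/m$ is nondecreasing on the positive integers,
\[
2^{|S'|}/|S'|\le2^{|S|}2^{|U|}/|S| .
\]
Summing over $U$ and over the $|S|$ choices of $j$ gives $\norm{N^{-1}KF_l}_*\le\delta\norm{F_l}_*$. If $k\in S'$, then $k\in S$ or $k\in U$. Therefore
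\[
\norm{N^{-1}KF_l}_{*,k}\le\delta\norm{F_l}_{*,k}+\sum_j\norm{c_j-1}_{*,k}\norm{F_l}_{*,j}.
\]
Summing over $l$ proves \eqref{eq:NK}.

Let $\Pi$ be the Fourier projection onto degrees at least $3$. Consider the compact convex set of odd families $T=\Pi T$ with $\tn T\le1$. For such $T$, put $\Phi_l=\sigma_l+T_l$ and $b_{kl}=\widehat{K\Phi_l}(\{k\})$, and define
\[
T'_l=(N-1)^{-1}\Big(\sum_kb_{kl}T_k-\Pi K\Phi_l\Big).
\]
Since $\tn\Phi\le3$, inequality \eqref{eq:NK} gives $\sn b\le3\delta$ and $\tn{T'}\le\frac12\cdot3\delta+\frac32\cdot6\delta\le11\delta$. By Brouwer's theorem, $T\mapsto T'$ has a fixed point. There $A\Phi_l=\Phi_l+\sum_kb_{kl}\Phi_k$. So the $\Phi_l$ span an invariant subspace of dimension $n$ whose eigenvalues are within $3\delta$ of $1$. This subspace is $\cH$.
\end{proof}

For $v\in\mathbb R^V$ we write $\Phi_v=\sum_lv_l\Phi_l$. Lemmas~\ref{lem:schur} and~\ref{lem:band} give $|\lambda-1|\le\delta$ and
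\begin{equation}\label{eq:gradPhi}
\big\lVert\big(\norm{\partial_i\Phi_v-v_i}_\infty\big)_i\big\rVert_q\le6\delta\norm v_q,\qquad1\le q\le\infty .
\end{equation}

Finally we recall the variational alternative of Rothaus \cite{Rot} (see \cite[Theorem 2.2.3]{SC}), and add to it the second-order condition.

\begin{lemma}\label{lem:min}
Suppose that $\lambda\Ent(f^2)\ge2\cE(f)$ for some nonconstant $f\ge0$. Then there are $\kappa\in(0,\lambda]$ and a nonconstant $f>0$ with $\pi[f^2]=1$ such that
\begin{equation}\label{eq:EL}
Af=\kappa f\log f .
\end{equation}
Moreover, the probability measure $\mu=f^2\pi$ satisfies
\begin{equation}\label{eq:poincare}
\kappa\Var_\mu(G)\le\sum_j\pi\big[c_j\,f\,\tau_jf\,(\partial_jG)^2\big]\qquad\text{for all }G .
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa\le\lambda$ be the infimum of $2\cE(f)/\Ent(f^2)$ over nonconstant $f\ge0$. If $\kappa=\lambda$, it is attained by hypothesis. If $\kappa<\lambda$, a normalized minimizing sequence stays away from $1$, because $\Ent(f^2)\sim2\Var_\pi(f)$ as $f\to1$. So it is attained by compactness, and $\kappa>0$.

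A minimizer $f$ has no zero. Otherwise $f(\sigma)=0<f(\sigma^j)$ for some $\sigma$ and $j$. Raising $f(\sigma)$ to $\epsilon$ would lower $\cE(f)$ by a quantity of order $\epsilon$, and change the entropy by $o(\epsilon)$.

The nonnegative functional $2\cE(f)-\kappa\Ent(f^2)$ thus has an interior zero. Its first variation gives \eqref{eq:EL}. If $\mu[G]=0$, its second variation in the direction $fG$ gives
\[
\cE(fG)-\kappa\,\mu[G^2\log f]\ge\kappa\,\mu[G^2].
\]
By \eqref{eq:EL} the left side is $\cE(fG)-\cE(f,fG^2)$. Expanding edge by edge shows that this is the right side of \eqref{eq:poincare}.
\end{proof}

\section{Reduction to an inequality of degree four}\label{sec:reduction}

We argue by contradiction, and fix $f$, $\kappa$ and $\mu$ as in Lemma~\ref{lem:min}. Put
\[
u=\log f,\qquad x_j=\partial_ju,\qquad s_j=\sigma_jx_j,\qquad g(s)=\tfrac12(1-e^{-2s}).
\]
Since $\tau_jf=e^{-2s_j}f$, equation \eqref{eq:EL} reads
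\begin{equation}\label{eq:ELu}
\kappa u=\sum_jc_j\,g(s_j).
\end{equation}
Taking a difference of \eqref{eq:ELu} along one well-chosen edge already shows that $x$ is uniformly small. Regularity of Log--Sobolev minimizers was exploited in a related way by Salez and Youssef \cite{SY}.

\begin{lemma}\label{lem:apriori}
We have $\kappa\ge1-2\delta$ and $\max_j\norm{x_j}_\infty\le3\sqrt\delta$.
\end{lemma}

\begin{proof}
Let $X=\max_j\norm{x_j}_\infty>0$. Since $\tau_is_i=-s_i$, we can choose $i$ and $\sigma$ with $s_i(\sigma)=X$. Subtract \eqref{eq:ELu} at $\sigma^i$ from \eqref{eq:ELu} at $\sigma$. The left side gives $2\kappa X$. The term $j=i$ gives at least $(1-\delta)\sinh2X$. For $j\ne i$,
\begin{equation}\label{eq:square}
s_j(\sigma)-s_j(\sigma^i)=s_i(\sigma)-s_i(\sigma^j)\ge0 .
\end{equation}
As $g$ is increasing and $|g|\le\sinh2X$ on $[-X,X]$, the term $j$ gives at least $-2\theta_{ij}\sinh2X$. Hence
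\[
(1-2\delta)\big(1+\tfrac23X^2\big)\le(1-2\delta)\frac{\sinh2X}{2X}\le\kappa\le1+\delta,
\]
and both claims follow.
\end{proof}

A \emph{field} is a family $a=(a_i)_{i\in V}$ of functions such that $a_i$ does not depend on $\sigma_i$. Examples are the gradients $\partial F=(\partial_iF)_i$ and the vectors in $\mathbb R^V$. For fields we define
\begin{equation}\label{eq:inner}
\inner{a,b}=\sum_i\pi[c_i\,f\,\tau_if\,a_ib_i]=\sum_i\mu[c_i\sech(2x_i)\,a_ib_i],
\qquad
\norm a_q^q=\sum_i\mu\big[|a_i|^q\big].
\end{equation}
The two expressions for $\inner{a,b}$ agree because $\pi c_i$ is $\tau_i$-invariant and $M_i(f^2)=f\,\tau_if\cosh2x_i$. By Lemma~\ref{lem:apriori},
\begin{equation}\label{eq:weights}
c_i\sech(2x_i)=1+O(\delta),\qquad\tau_i\mu\le C\mu .
\end{equation}
In particular $\tau_i$ is bounded on each $L_q(\mu)$ by an absolute constant. We use this without further mention.

We now take all the differences of \eqref{eq:ELu}. Let $x_{ij}=\partial_i\partial_ju$, and set $\gamma_{ii}=1$ and
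\[
\gamma_{ij}=e^{-2M_is_j}\,\frac{\sinh2x_{ij}}{2x_{ij}}\qquad(i\ne j),
\]
where the fraction is $1$ if $x_{ij}=0$. This is the slope of the secant of $g$ between $s_j$ and $\tau_is_j$. Define the fields
\begin{align*}
(\bT G)_i&=\sum_j\gamma_{ij}\,\partial_iA_jG,\\
\Psi_i&=(M_ic_i)\big(\tfrac12\sinh2x_i-x_i\big),\\
R_i&=-\partial_ic_i\,\sinh^2x_i+\sum_{j\ne i}\partial_ic_j\,\big(M_ig(s_j)-\gamma_{ij}M_is_j\big).
\end{align*}
The field $\Psi$ measures the gain in the Hermite--Hadamard inequality $\frac12\int_{-x}^xe^{2t}\,dt\ge x$, $x\ge0$. It plays the part of the secant estimate in \cite{Yao}.

\begin{lemma}\label{lem:difference}
We have
\begin{equation}\label{eq:diff}
\bT u-\kappa x=-\Psi-R .
\end{equation}
Moreover, $W_{ij}=\gamma_{ij}\,f\,\tau_if$ is symmetric in $(i,j)$ and depends neither on $\sigma_i$ nor on $\sigma_j$. The form
\begin{equation}\label{eq:symmetric}
\inner{\partial F,\bT G}=\sum_{i,j}\pi[W_{ij}\,A_iF\,A_jG]
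\end{equation}
is symmetric in $F$ and $G$.
\end{lemma}

\begin{proof}
Apply $\partial_i$ to \eqref{eq:ELu}, and note that $A_ju=c_js_j$. For $j\ne i$ we have $\partial_ig(s_j)=\gamma_{ij}\partial_is_j$, so \eqref{eq:leibniz} gives
\[
\partial_i\big(c_jg(s_j)\big)=\gamma_{ij}\,\partial_iA_ju+\partial_ic_j\,\big(M_ig(s_j)-\gamma_{ij}M_is_j\big).
\]
For $j=i$ we have $g(s_i)=\frac12\sigma_i\sinh2x_i-\sinh^2x_i$ and $\partial_iA_iu=(M_ic_i)x_i$. Hence
\[
\partial_i\big(c_ig(s_i)\big)=\partial_iA_iu+\Psi_i-\partial_ic_i\,\sinh^2x_i .
\]
Summing over $j$ proves \eqref{eq:diff}.

Next, $W_{ii}=e^{2M_iu}$. For $i\ne j$ we have $M_iu-M_is_j=M_iM_ju$, so
\[
W_{ij}=e^{2M_iM_ju}\,\frac{\sinh2x_{ij}}{2x_{ij}} .
\]
This has the stated properties. Formula \eqref{eq:symmetric} follows from \eqref{eq:ibp} with $Z=W_{ij}\partial_iF$.
\end{proof}

We will pair \eqref{eq:diff} with the gradient of an element of $\cH$ that approximates $u$. By \eqref{eq:gradPhi}, the map $v\mapsto(\mu[\partial_i\Phi_v])_i$ is within $6\delta$ of the identity on $\ell_4$. So there is a unique $v\in\mathbb R^V$ such that the functions
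\[
\Phi=\Phi_v,\qquad w=u-\Phi,\qquad y_i=\partial_iw
\]
satisfy
\begin{equation}\label{eq:centered}
\mu[y_i]=0\quad\text{for all }i,\qquad\text{and then}\qquad\norm v_4\le2\norm x_4 .
\end{equation}
Since $\cH$ is invariant, $(A-\kappa)\Phi=\Phi_r$ for some $r\in\mathbb R^V$. Therefore
\begin{equation}\label{eq:TPhi}
\bT\Phi-\kappa\,\partial\Phi=\partial\Phi_r+R',
\qquad
R'_i=\sum_{j\ne i}(\gamma_{ij}-1)\,\partial_iA_j\Phi .
\end{equation}
Define
\[
Q_2=\inner{x,\partial\Phi_r},\qquad
Q_4=\inner{\partial\Phi,\Psi},\qquad
Q_3=-\inner{\partial\Phi,R}-\inner{x,R'} .
\]
The subscript is the degree of the leading term in the fields $x$, $\partial\Phi$ and $\partial\Phi_r$.

\begin{theorem}\label{thm:identity}
We have $Q_2+Q_4-Q_3=0$.
\end{theorem}

\begin{proof}
By \eqref{eq:symmetric}, $\inner{\partial\Phi,\bT u-\kappa x}=\inner{x,\bT\Phi-\kappa\,\partial\Phi}$. Insert \eqref{eq:diff} on the left and \eqref{eq:TPhi} on the right.
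\end{proof}

All the remaining work goes into the next lemma.

\begin{lemma}\label{lem:key}
If $\delta_0$ is small enough, then
\[
Q_2+Q_4-Q_3\ge\tfrac14\big(\norm r_2^2+\norm x_4^4\big).
\]
\end{lemma}

The terms $Q_2$ and $Q_4$ are estimated in Proposition~\ref{prop:even}, and $Q_3$ in Proposition~\ref{prop:cubic}. We first derive the results of the introduction.

\begin{proof}[Proof of Theorems~\ref{thm:hyper} and~\ref{thm:lsi}]
Theorem~\ref{thm:identity} and Lemma~\ref{lem:key} force $x=0$, although $f$ is nonconstant. So the hypothesis of Lemma~\ref{lem:min} never holds. In other words, for every $\delta_0$-admissible family,
\[
\lambda\Ent(f^2)<2\cE(f)\qquad\text{for all nonconstant }f\ge0 .
\]
The functions $1+\epsilon\varphi$, with $A\varphi=\lambda\varphi$, show that the constant is optimal. By Lemma~\ref{lem:ising}, this proves Theorem~\ref{thm:lsi} with $\beta_0=\delta_0/10$.

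Gross's theorem \cite{Gro} states that, for a reversible Markov semigroup, the inequality $\Ent(f^2)\le C'\cE(f)$ implies $\norm{P_t}_{p\to q}\le1$ for $t\ge\frac{C'}4\log\frac{q-1}{p-1}$. Together with \eqref{eq:lower}, this gives Theorem~\ref{thm:hyper}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
For $F>0$ we have $\cE(F,\log F)\ge4\cE(\sqrt F)\ge2\lambda\Ent(F)$, where the first inequality is \cite[Lemma 2.7]{DSC}. Integrating along the semigroup gives the decay, and $F=1+\epsilon\varphi$ shows that the rate is optimal. On the ring,
\[
A\sigma_j=\sigma_j-\tfrac12\tanh(2J)(\sigma_{j-1}+\sigma_{j+1}).
\]
The linear functions form an invariant subspace with eigenvalues $1-\tanh(2J)\cos(2\pi k/n)$. By Lemma~\ref{lem:band} this subspace is $\cH$, so $\lambda=1-\tanh2J$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mixing}]
Given all the other spins, each spin takes either value with probability at least $(1-\delta)/2\ge1/3$. Hence $\pi(\sigma)\ge3^{-n}$, and the density of a Dirac mass has $L_{1+1/n}$ norm at most $3$. Theorem~\ref{thm:hyper} and the spectral gap give
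\[
d_2\Big(\frac{\log n}{2\lambda}+s\Big)\le3e^{-\lambda s},\qquad s\ge0 .
\]
For $2\le q<\infty$, Theorem~\ref{thm:hyper} also gives $d_q\big(t+\frac{\log(q-1)}{2\lambda}\big)\le d_2(t)$. By reversibility, $d_\infty(2t)=d_2(t)^2$. Since $d_q$ increases with $q$, this proves the upper bounds and reduces the lower bounds to $q=1$.

For $q=1$ we use Wilson's method \cite{Wil}. Let $E=\{e\in\mathbb R^V:A\Phi_e=\lambda\Phi_e\}$. The vector $e$ consists of the Fourier coefficients of $\Phi_e$ of degree one, so $E$ is invariant under the symmetries of $J$. By transitivity, the coordinates of a standard Gaussian vector in $E$ all have variance $(\dim E)/n$. Comparing its expected $\ell_1$ and $\ell_2$ norms, we find $e\in E$ with $\norm e_2=1$ and $\norm e_1\ge\sqrt n/2$.

Start the chain $(X_t)$ from a configuration with $\sigma_le_l=|e_l|$ for all $l$. Then
\[
\mathbb E\,\Phi_e(X_t)=e^{-\lambda t}\Phi_e(\sigma)\ge e^{-\lambda t}(1-11\delta)\norm e_1\ge\tfrac14e^{-\lambda t}\sqrt n .
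\]
By \eqref{eq:gradPhi},
\[
\Var\Phi_e(X_t)=\int_0^te^{-2\lambda(t-s)}P_s\Big(2\sum_jc_j(\partial_j\Phi_e)^2\Big)(\sigma)\,ds\le C .
\]
Under $\pi$, the function $\Phi_e$ has mean zero and obeys the same variance bound. Chebyshev's inequality now gives $d_1(t)\ge2-Ce^{2\lambda t}/n$.
\end{proof}

\begin{remark}
The proof of Theorems~\ref{thm:hyper} and~\ref{thm:lsi} uses only admissibility. It therefore also covers even interactions of several spins that are small in the norm $\tn\cdot$. It covers the Metropolis rates $c_j=\min(1,e^{-2\sigma_j\ell_j})$ on graphs of maximal degree $\Delta$ as well, with $\beta_0$ depending on $\Delta$.
\end{remark}

\section{Proof of Lemma~\ref{lem:key}: the quadratic and quartic terms}\label{sec:even}

We keep the notation of Section~\ref{sec:reduction}, and put
\[
\varrho=\norm x_4^2,\qquad
\xi_j=\norm{x_j}_{L_4(\mu)},\qquad
\zeta_j=\norm{y_j}_{L_2(\mu)},\qquad
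\phi_j=\norm{\partial_j\Phi}_\infty .
\]
Then $\norm\zeta_2=\norm y_2$. By \eqref{eq:gradPhi} and \eqref{eq:centered},
\begin{equation}\label{eq:sizes}
\norm\xi_4+\norm v_4+\norm\phi_4\le C\sqrt\varrho .
\end{equation}

We begin with the remainders. Let $z_{ij}=\max(|x_j|,|\tau_ix_j|)$, so that $\norm{z_{ij}}_{L_4(\mu)}\le C\xi_j$. For a field $a$, define
\[
R^0_i(a)=-\partial_ic_i\,a_i^2+\sum_{j\ne i}\partial_ic_j\;a_j\,\tau_ia_j .
\]

\begin{lemma}\label{lem:remainders}
For $i\ne j$,
\begin{equation}\label{eq:taylor}
|\gamma_{ij}-1+2M_is_j|\le Cz_{ij}^2,
\qquad
|R_i-R_i^0(x)|\le C\sum_k\theta_{ik}z_{ik}^3 .
\end{equation}
There is a nonnegative array $a$ with $\sn a\le C\delta$ such that
\begin{equation}\label{eq:array}
\norm{\partial_iA_j\Phi}_\infty\le\sum_la_{ijl}|v_l|\qquad(i\ne j).
\end{equation}
Finally, $\norm\Psi_2+\norm R_2+\norm{R'}_2\le C\sqrt\delta\,\varrho$.
\end{lemma}

\begin{proof}
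Put $m=M_is_j$. Then $|m|+|x_{ij}|=z_{ij}\le3\sqrt\delta$, and
\begin{align*}
\gamma_{ij}&=1-2m+O(z_{ij}^2),\\
M_ig(s_j)&=\tfrac12(1-e^{-2m}\cosh2x_{ij})=m-m^2-x_{ij}^2+O(z_{ij}^3).
\end{align*}
Thus $M_ig(s_j)-\gamma_{ij}m=m^2-x_{ij}^2+O(z_{ij}^3)$, and $m^2-x_{ij}^2=x_j\,\tau_ix_j$. Together with $\sinh^2x_i=x_i^2+O(|x_i|^3)$, this proves \eqref{eq:taylor}.

For $i\ne j$, formula \eqref{eq:leibniz} gives
\begin{equation}\label{eq:dAPhi}
\sigma_j\,\partial_iA_j\Phi_l=\partial_i(c_j\partial_j\Phi_l)=c_j\,\partial_i\partial_jT_l+\partial_ic_j\;\tau_i\partial_j\Phi_l .
\end{equation}
So \eqref{eq:array} follows from Lemma~\ref{lem:schur}(2) and (3).

Lastly, $|\Psi_i|\le C|x_i|^3\le C\sqrt\delta\,x_i^2$, and
\[
\norm{R_i}_{L_2(\mu)}\le C\sum_j\theta_{ij}\xi_j^2,
\qquad
\norm{R'_i}_{L_2(\mu)}\le C\sum_{j,l}a_{ijl}\,\xi_j|v_l| .
\]
Apply Lemma~\ref{lem:schur}(1) and \eqref{eq:sizes}.
\end{proof}

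The second variation now shows that $w$ is of second order. The integration by parts below is a weighted form of the discrete Bochner identity; compare \cite{BCDP}.

\begin{proposition}\label{prop:w}
We have $\norm y_2\le C\sqrt\delta\,(\varrho+\norm r_2)$.
\end{proposition}

\begin{proof}
We bound $B=\inner{y,\bT w-\kappa y}$ from below and from above. Let $y_{ij}=\partial_i\partial_jw$.

\smallskip\noindent\textbf{Lower bound.}
Since $\partial_iA_iw=(M_ic_i)y_i$ and $M_ic_i-\kappa=O(\delta)$,
\[
B\ge\sum_{i\ne j}\pi[W_{ij}\,c_i\,y_i\,\partial_iA_jw]-C\delta\norm y_2^2 .
\]
By \eqref{eq:leibniz}, $\partial_iA_jw=\sigma_j(c_jy_{ij}+\partial_ic_j\,\tau_iy_j)$. For the first of these two terms, we apply \eqref{eq:ibp} at the site $j$ with $Z=W_{ij}y_{ij}$, and then \eqref{eq:leibniz} again:
\[
\pi[c_jW_{ij}y_{ij}\,\sigma_j\,c_iy_i]=\pi\big[c_jW_{ij}y_{ij}\,(c_iy_{ij}+\partial_jc_i\,\tau_jy_i)\big].
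\]
By Lemma~\ref{lem:apriori}, $f^2/2\le W_{ij}\le2f^2$. Also $|y_{ij}|\le\frac12(|y_i|+|\tau_jy_i|)$. It follows that
\[
\pi[W_{ij}\,c_i\,y_i\,\partial_iA_jw]\ge\tfrac14\mu[y_{ij}^2]-C\theta_{ij}\zeta_i\zeta_j-C\theta_{ji}\zeta_i^2 .
\]
The errors sum to at most $C\delta\norm y_2^2$. Since $\mu[y_i]=0$, inequality \eqref{eq:poincare} applied to $G=y_i$ gives $\mu[y_i^2]\le4\sum_{j\ne i}\mu[y_{ij}^2]$. Hence
\[
B\ge\big(\tfrac1{16}-C\delta\big)\norm y_2^2\ge\tfrac1{20}\norm y_2^2 .
\]

\smallskip\noindent\textbf{Upper bound.}
By \eqref{eq:diff} and \eqref{eq:TPhi},
\[
B=-\inner{y,\Psi+R+R'}-\inner{y,\partial\Phi_r}.
\]
The first term is at most $C\sqrt\delta\,\varrho\norm y_2$, by Lemma~\ref{lem:remainders}. In the second we use $\mu[y_i]=0$ once more:
\begin{equation}\label{eq:yr}
|\inner{y,\partial\Phi_r}|=\Big|\sum_i\mu\big[y_i\big(c_i\sech(2x_i)\,\partial_i\Phi_r-r_i\big)\big]\Big|\le C\delta\norm y_2\norm r_2,
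\end{equation}
by \eqref{eq:weights} and \eqref{eq:gradPhi}. Comparing the two bounds proves the proposition.
\end{proof}

The spectral information about $\cH$ concerns $\pi$, whereas $Q_2$ and $Q_3$ are expectations under $\mu$. We compare the two measures through the Poisson equation, as in Stein's method for Glauber dynamics \cite{BN,RR}. For a function $H$, let
\[
D(H)=\big\lVert\big(\norm{\partial_kH}_\infty\big)_k\big\rVert_{4/3}.
\]

\begin{lemma}\label{lem:compare}
For every function $H$, we have $|\mu[H]-\pi[H]|\le C\sqrt\varrho\,D(H)$.
\end{lemma}

\begin{proof}
Let $G$ solve $AG=H-\pi[H]$, and put $d_i=\norm{\partial_iG}_\infty$. Fix $i$, and choose $\sigma$ at which $\sigma_i\partial_iG=d_i$. Then \eqref{eq:square} holds with $G$ in place of $u$. Subtracting the equation at $\sigma^i$ from the equation at $\sigma$ gives
\[
(1-\delta)d_i\le\norm{\partial_iH}_\infty+\sum_{j\ne i}\theta_{ij}d_j .
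\]
Hence $\norm d_{4/3}\le2D(H)$. By \eqref{eq:ibp} with $Z=f\,\tau_jf\,\partial_jG$ and the constant function, $\mu[e^{-2s_j}A_jG]=0$. Therefore
\[
|\mu[H]-\pi[H]|=\Big|\sum_j\mu\big[(1-e^{-2s_j})A_jG\big]\Big|\le C\sum_j\xi_jd_j\le C\norm\xi_4\,D(H).\qedhere
\]
\end{proof}

To estimate $D$ we use the following consequence of \eqref{eq:leibniz}:
\begin{equation}\label{eq:product}
\norm{\partial_k(F_1\cdots F_m)}_\infty\le\sum_a\norm{\partial_kF_a}_\infty\prod_{b\ne a}\norm{F_b}_\infty .
\end{equation}
Applying $\tau_i$ or $M_i$ to a factor increases none of these norms.

\begin{proposition}\label{prop:even}
We have
\[
Q_2+Q_4\ge\big(\tfrac12-C\sqrt\delta\big)\big(\norm r_2^2+\varrho^2\big).
\]
\end{proposition}

\begin{proof}
\textbf{The quadratic term.}
Let $H_2=\sum_ic_i\,\partial_i\Phi\,\partial_i\Phi_r$, so that $\pi[H_2]=\cE(\Phi,(A-\kappa)\Phi)$. On $\cH$ we have $0\le A-\kappa\le3\delta\le1$, and hence $A(A-\kappa)\ge A(A-\kappa)^2$. With \eqref{eq:gradPhi}, this gives
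\[
\pi[H_2]\ge\cE(\Phi_r)\ge\tfrac12\norm r_2^2 .
\]

Expand $H_2=\sum_{i,l,l'}v_lr_{l'}\,c_i\,\partial_i\Phi_l\,\partial_i\Phi_{l'}$ and apply \eqref{eq:product}. The differentiated factor is $\partial_kc_i$, $\partial_k\partial_iT_l$ or $\partial_k\partial_iT_{l'}$, and its array of sup norms has norm $O(\delta)$. The other factors give arrays of norm $O(1)$, and any two factors share only the index $i$. By Lemma~\ref{lem:schur},
\[
D(H_2)\le C\delta\norm v_4\norm r_2 .
\]
So Lemma~\ref{lem:compare} yields $|\mu[H_2]-\pi[H_2]|\le C\delta\varrho\norm r_2$.

Since $|1-\sech2x_i|\le C\sqrt\delta\,|x_i|$, we also have
\[
|\inner{\partial\Phi,\partial\Phi_r}-\mu[H_2]|\le C\sqrt\delta\sum_i\xi_i\phi_i\norm{\partial_i\Phi_r}_\infty\le C\sqrt\delta\,\varrho\norm r_2 .
\]
Recalling that $x=\partial\Phi+y$ and using \eqref{eq:yr}, we obtain
\[
Q_2\ge\tfrac12\norm r_2^2-C\sqrt\delta\,(\varrho+\norm y_2)\norm r_2 .
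\]

\smallskip\noindent\textbf{The quartic term.}
For every real $t$ we have $t(\frac12\sinh2t-t)\ge\frac23t^4$. By \eqref{eq:weights} and Lemma~\ref{lem:remainders},
\[
Q_4=\inner{x,\Psi}-\inner{y,\Psi}\ge\tfrac12\varrho^2-C\sqrt\delta\,\varrho\norm y_2 .
\]

Add the two estimates, bound $\norm y_2$ by Proposition~\ref{prop:w}, and use $2\varrho\norm r_2\le\varrho^2+\norm r_2^2$.
\end{proof}

\section{Proof of Lemma~\ref{lem:key}: the cubic term}\label{sec:cubic}

Estimating each summand of $Q_3$ in absolute value gives a bound of order $\delta\norm x_3^3$. The quartic term cannot absorb this when $x$ is very small. We gain the missing degree from the spin-flip symmetry. Consider the cubic polynomial in $v$ given by
\begin{equation}\label{eq:H3}
H_3=\sum_ic_i\,\partial_i\Phi\,\Big(R_i^0(\partial\Phi)-2\sum_{j\ne i}(M_i\partial_j\Phi)\;\partial_i(c_j\partial_j\Phi)\Big).
\end{equation}

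\begin{lemma}\label{lem:replace}
We have $|Q_3+\mu[H_3]|\le C\delta\,\varrho\,(\varrho+\norm y_2)$.
\end{lemma}

\begin{proof}
Write both terms of $-Q_3$ using the second expression in \eqref{eq:inner}. Recall that $|1-\sech2x_i|\le C|x_i|$.

In $\inner{\partial\Phi,R}$, replace in turn $\sech2x_i$ by $1$, then $R_i$ by $R_i^0(x)$, and then $R_i^0(x)$ by $R_i^0(\partial\Phi)$. This produces the first part of $\mu[H_3]$. By \eqref{eq:taylor} and H\"older's inequality for $\mu$, the three errors add up to at most
\[
C\sum_{i,j}\theta_{ij}\,\phi_i\big(\xi_i\xi_j^2+\xi_j^3+\zeta_j(\xi_j+\phi_j)\big).
\]

In $\inner{x,R'}$, replace in turn $\sech2x_i$ by $1$, then $\gamma_{ij}-1$ by $-2\sigma_jM_ix_j$, then $x_i$ by $\partial_i\Phi$, and finally $x_j$ by $\partial_j\Phi$. By the first equality in \eqref{eq:dAPhi}, this produces the second part of $\mu[H_3]$. By \eqref{eq:taylor} and \eqref{eq:array}, the four errors add up to at most
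\[
C\sum_{i,j,l}a_{ijl}\,|v_l|\big(\xi_i^2\xi_j+\xi_i\xi_j^2+\zeta_i\xi_j+\phi_i\zeta_j\big).
\]

Each monomial in these two sums has either four factors taken from $\xi,\phi,v\in\ell_4$, or two such factors and one factor $\zeta\in\ell_2$. Both $\theta$ and $a$ have norm $O(\delta)$. Lemma~\ref{lem:schur}(1) and \eqref{eq:sizes} complete the proof.
\end{proof}

\begin{lemma}\label{lem:odd}
We have $\pi[H_3]=0$ and $D(H_3)\le C\delta\varrho^{3/2}$.
\end{lemma}

\begin{proof}
The functions $c_j$ and $\partial_j\Phi$ are even. Hence $\partial_ic_j$ and $\partial_i(c_j\partial_j\Phi)$ are odd. Each summand of \eqref{eq:H3} contains exactly one odd factor, so $H_3$ is odd. Since $\pi$ is even, $\pi[H_3]=0$.

Expand $H_3$ in powers of $v$, using \eqref{eq:dAPhi}. The coefficient of $v_lv_{l'}v_{l''}$ is a sum over $i$ and $j$ of products of two types. Up to bounded numerical factors, and to operators $\tau_i$ or $M_i$ acting on single factors, they are
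\[
\partial_ic_j\cdot\partial_i\Phi_l\cdot\partial_j\Phi_{l'}\cdot\partial_j\Phi_{l''}
\qquad\text{and}\qquad
\partial_i\partial_jT_{l''}\cdot\partial_i\Phi_l\cdot\partial_j\Phi_{l'},
\]
multiplied by $c_i$ or by $c_ic_j$.

In both types, the array of sup norms of the first factor has norm $O(\delta)$. Each later factor gives an array of norm $O(1)$ that shares exactly one index with the factors before it. By Lemma~\ref{lem:schur}(3), these statements remain true when any one factor is differentiated in a new index $k$. So \eqref{eq:product} and Lemma~\ref{lem:schur}(2) give
\[
\norm{\partial_kH_3}_\infty\le\sum_{l,l',l''}b_{kll'l''}\,|v_lv_{l'}v_{l''}|,\qquad\sn b\le C\delta .
\]
By Lemma~\ref{lem:schur}(1), $D(H_3)\le C\delta\norm v_4^3\le C\delta\varrho^{3/2}$.
\end{proof}

\begin{proposition}\label{prop:cubic}
We have $|Q_3|\le C\delta\,(\norm r_2^2+\varrho^2)$.
\end{proposition}

\begin{proof}
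Lemmas~\ref{lem:compare} and~\ref{lem:odd} give $|\mu[H_3]|\le C\delta\varrho^2$. Combine this with Lemma~\ref{lem:replace} and Proposition~\ref{prop:w}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Since $\varrho^2=\norm x_4^4$, Propositions~\ref{prop:even} and~\ref{prop:cubic} give
\[
Q_2+Q_4-Q_3\ge\big(\tfrac12-C\sqrt\delta\big)\big(\norm r_2^2+\norm x_4^4\big).
\]
The constant $C$ is absolute, so it suffices to choose $\delta_0$ with $C\sqrt{\delta_0}\le1/4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJKPV} N. Anari, V. Jain, F. Koehler, H. T. Pham and T.-D. Vuong, \emph{Entropic independence: optimal mixing of down-up random walks}, Proc. STOC 2022.

\bibitem{BB} R. Bauerschmidt and T. Bodineau, \emph{A very simple proof of the LSI for high temperature spin systems}, J. Funct. Anal. 276 (2019).

\bibitem{BD} R. Bauerschmidt and B. Dagallier, \emph{Log-Sobolev inequality for near critical Ising models}, Comm. Pure Appl. Math. 77 (2024).

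\bibitem{Bec} W. Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. 102 (1975).

\bibitem{Bon} A. Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier 20 (1970).

\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta, \emph{Spectral gap estimates for interacting particle systems via a Bochner-type identity}, J. Funct. Anal. 232 (2006).

\bibitem{BN} G. Bresler and D. Nagaraj, \emph{Stein's method for stationary distributions of Markov chains and application to Ising models}, Ann. Appl. Probab. 29 (2019).

\bibitem{CMT} P. Caputo, G. Menz and P. Tetali, \emph{Approximate tensorization of entropy at high temperature}, Ann. Fac. Sci. Toulouse Math. 24 (2015).

\bibitem{CMS} P. Caputo, F. M\"unch and J. Salez, \emph{Entropy and curvature: beyond the Peres--Tetali conjecture}, Trans. Amer. Math. Soc. 378 (2025).

\bibitem{CS} G.-Y. Chen and Y.-C. Sheu, \emph{On the log-Sobolev constant for the simple random walk on the $n$-cycle: the even cases}, J. Funct. Anal. 202 (2003).

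\bibitem{DSC} P. Diaconis and L. Saloff-Coste, \emph{Logarithmic Sobolev inequalities for finite Markov chains}, Ann. Appl. Probab. 6 (1996).

\bibitem{FI} R. L. Frank and P. Ivanisvili, \emph{The sharp log Sobolev inequality on finite cycles}, Adv. Math. 502 (2026); arXiv:2605.29035.

\bibitem{Gro} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975).

\bibitem{HS} R. Holley and D. Stroock, \emph{Logarithmic Sobolev inequalities and stochastic Ising models}, J. Stat. Phys. 46 (1987).

\bibitem{LY} S. L. Lu and H.-T. Yau, \emph{Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics}, Comm. Math. Phys. 156 (1993).

\bibitem{LS13} E. Lubetzky and A. Sly, \emph{Cutoff for the Ising model on the lattice}, Invent. Math. 191 (2013).

\bibitem{LS17} E. Lubetzky and A. Sly, \emph{Universality of cutoff for the Ising model}, Ann. Probab. 45 (2017).

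\bibitem{MO} F. Martinelli and E. Olivieri, \emph{Approach to equilibrium of Glauber dynamics in the one phase region. II. The general case}, Comm. Math. Phys. 161 (1994).

\bibitem{Mar} K. Marton, \emph{Logarithmic Sobolev inequalities in discrete product spaces}, Combin. Probab. Comput. 28 (2019).

\bibitem{Min} R. A. Minlos, \emph{Invariant subspaces of the stochastic Ising high temperature dynamics}, Markov Process. Related Fields 2 (1996).

\bibitem{RR} G. Reinert and N. Ross, \emph{Approximating stationary distributions of fast mixing Glauber dynamics, with applications to exponential random graphs}, Ann. Appl. Probab. 29 (2019).

\bibitem{Rot} O. S. Rothaus, \emph{Logarithmic Sobolev inequalities and the spectrum of Sturm--Liouville operators}, J. Funct. Anal. 39 (1980).

\bibitem{SY} J. Salez and P. Youssef, \emph{Intrinsic regularity in the discrete log-Sobolev inequalities}, preprint (2025).

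\bibitem{SC} L. Saloff-Coste, \emph{Lectures on finite Markov chains}, Lecture Notes in Math. 1665, Springer, 1997.

\bibitem{SZ} D. W. Stroock and B. Zegarli\'nski, \emph{The logarithmic Sobolev inequality for discrete spin systems on a lattice}, Comm. Math. Phys. 149 (1992).

\bibitem{Wil} D. B. Wilson, \emph{Mixing times of lozenge tiling and card shuffling Markov chains}, Ann. Appl. Probab. 14 (2004).

\bibitem{XZ} X. Xie and H. Zhang, \emph{Sharp log-Sobolev inequalities and quartic stability on finite cyclic groups}, arXiv:2606.02847.

\bibitem{Yao} G. Yao, \emph{A complete solution of optimal hypercontractivity and Log--Sobolev inequalities on cyclic groups $\mathbb Z_n$ for $n\ge4$}, arXiv:2605.30867.

\end{thebibliography}

\end{document}
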